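\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\title[Large Deviations in Critical Long-Range Percolation]
{Large Deviations for Distances in Critical Long-Range Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

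\begin{document}

\begin{abstract}
Consider long-range percolation on $\Z^d$, $d\ge1$, where neighbors are always joined and distant points $x,y$ are joined with probability about $\beta|x-y|^{-2d}$. Graph distances at scale $n$ are known to be of order $n^\theta$ for some $\theta\in(0,1)$. Their upper tail is stretched exponential, with an exponent known to lie between $1/(1-\theta)$ and $d/(1-\theta)$. We prove that the exponent is $p=d/(1-\theta)$, and we find the logarithmic asymptotics of the tail: the rate for the distance between two sets is a fixed multiple of their $p$-capacity. Given that this distance is large, the distance function from one of the sets converges to the $p$-harmonic potential. We also obtain the exact modulus of continuity of the scaling limit, in terms of the best constant in Morrey's inequality.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

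Let $d\ge1$ and $\beta>0$, and let $|\cdot|$ and $|\cdot|_\infty$ be the Euclidean and the maximum norm on $\R^d$. Under a probability measure $\PP$, each pair of distinct points $x,y\in\Z^d$ is joined by an edge, independently of all other pairs, with probability $1-e^{-\beta J(x,y)}$, where
$$J(x,y)=\int_{x+[0,1)^d}\int_{y+[0,1)^d}\frac{dv\,dw}{|v-w|^{2d}}.$$
If $|x-y|_\infty=1$ then $J(x,y)=\infty$ and the edge is always present. Otherwise $J(x,y)$ is of order $|x-y|^{-2d}$. This is critical long-range percolation. The word ``critical'' refers to the exponent $2d$, which makes the model self-similar.

For $\Lambda\subset\Z^d$, let $D_\Lambda$ be the graph distance in the subgraph induced by $\Lambda$, and let $\Diam(\Lambda)$ be the diameter of this subgraph. We write $D=D_{\Z^d}$ and $Q_n=\{0,\dots,n-1\}^d$. The distance between two sets is the infimum of the distances between their points. For $\ell\in\N$, let $a_\ell$ be the median of $D(0,(\ell,\dots,\ell))$ and put
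$$\rho_\ell(x,y)=a_\ell^{-1}D(\fl{\ell x},\fl{\ell y}),\qquad x,y\in\R^d,$$
the integer part being taken in each coordinate. Unless we say otherwise, $c$ and $C$ are positive constants which depend only on $d$ and $\beta$ and may change between occurrences.

The typical behavior of the distance is described by the following known result.

\begin{theorem}\label{th:known}~
\begin{enumerate}
\item There exists $\theta=\theta(d,\beta)\in(0,1)$ such that $c\ell^\theta\le a_\ell\le C\ell^\theta$ for all $\ell$, and such that the family $\{n^{-\theta}\Diam(Q_n)\}_{n\in\N}$ is tight.
\item As $\ell\to\infty$, $\rho_\ell$ converges in law, for the topology of local uniform convergence, to a continuous random pseudometric $\rho$ on $\R^d$. Almost surely, $\rho(0,\R^d\setminus[-1,1]^d)>0$.
\item If $\phi$ is a similarity of $\R^d$ with ratio $\lambda$, then $\rho(\phi(\cdot),\phi(\cdot))$ has the law of $\lambda^\theta\rho$.
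\end{enumerate}
\end{theorem}

Part (1) is due to B\"aumler \cite[Theorem 1.1]{B1}, following work of Ding and Sly \cite{DS} in one dimension. Parts (2) and (3) are due to Ding, Fan and Huang \cite[Theorems 1.1 and 1.4]{DFH}. Their list of axioms for $\rho$ contains translations and dilations. Orthogonal maps are covered as well, because the axioms determine $\rho$ up to a deterministic factor and are also satisfied by the limit of an isotropic continuum model \cite[Theorems 1.5 and 1.10]{DFH}. Theorem \ref{th:known} is the only result on the model that our proofs use.

Our subject is the probability that a distance is much larger than its typical value. The two tails are very different. One well placed edge makes a distance small, and B\"aumler \cite[Theorem 1.4]{B2} showed that $\PP(D(0,x)\le\epsilon|x|^\theta)$ is of order $\epsilon^{2d/\theta}$ in every dimension. To make a distance large, one has to slow down all paths at once. In \cite[Section 6]{B1} it is shown that
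\begin{equation}\label{eq:moment}
\sup_n\EE\exp\big((n^{-\theta}\Diam(Q_n))^\eta\big)
\end{equation}
is finite for $\eta<1/(1-\theta)$ and infinite for $\eta>d/(1-\theta)$. The two exponents agree only when $d=1$, and it is pointed out in \cite{B2} that the upper tail is the less well understood of the two. The bound with $\eta<1/(1-\theta)$ is the one appearing in the axioms of \cite{DFH}. Nearly matching tail exponents for the effective resistance in one dimension were recently obtained in \cite{FHK}.

We describe informally why the larger exponent should be the right one. Let
$$p=\frac d{1-\theta},\qquad\text{so that}\qquad p>d\quad\text{and}\quad\theta p=p-d.$$
Divide a region of size $n=K\ell$ into about $K^d$ blocks of size $\ell$. With probability $e^{-O(K^d)}$ no block has an edge longer than $\ell$ and every block takes order $\ell^\theta$ steps to cross. Crossing the region then takes order $K\ell^\theta=tn^\theta$ steps, where $t=K^{1-\theta}$, and $K^d=t^p$. The difficulty is to rule out cheaper strategies, such as a thin wall of extremely slow blocks or a trap around an endpoint. In first-passage percolation both kinds of behavior occur. For bounded weights the cost is of the order of the volume \cite{K,CZ}, and the existence of the rate was proved much later \cite{BGS,V}. For weights with tail $e^{-t^r}$, $r\le d$, traps are cheaper, and Cosco and Nakajima \cite{CN} expressed their cost through a discrete capacity. In the present model the role of the weights is played by the diameters of the blocks, whose tail is the very thing to be determined.

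Our first result closes the gap between the two exponents.

\begin{theorem}\label{th:order}
Let $n\in\N$, $x\in\Z^d$ with $|x|_\infty=n$, and $1\le t\le n^{1-\theta}$. Then
$$e^{-Ct^p}\le\PP(D(0,x)\ge tn^\theta)\le\PP(\Diam(Q_{n+1})\ge tn^\theta)\le Ce^{-ct^p}.$$
\end{theorem}

For $t>n^{1-\theta}$ both probabilities are zero. In particular, \eqref{eq:moment} is finite for all $\eta<p$. The main content of the theorem is the last inequality; the exponent in the first one is that of \cite{B1}.

To state the exact asymptotics we need some definitions. By a \emph{cube} we mean a closed cube in $\R^d$ with sides parallel to the axes. Let $\Omega$ be a cube or $\R^d$. For $u:\Omega\to\R$, let
$$I_\Omega(u)=\int_\Omega|\nabla u|^p\,dx$$
if $u$ is continuous and its weak gradient is in $L^p(\Omega)$, and let $I_\Omega(u)=\infty$ otherwise. The $p$-capacity of two disjoint, nonempty, compact sets $A,B\subset\Omega$ is
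$$\Capa(A,B;\Omega)=\inf\{I_\Omega(u):u=0\text{ on }A,\ u=1\text{ on }B\}.$$
As $p>d$, it is positive even when $A$ and $B$ are points. By Morrey's inequality and strict convexity there is a unique minimizer $u_{A,B}$, the $p$-harmonic potential. It takes values in $[0,1]$.

We use two parameters, an integer $\ell\ge1$ and a real number $K\ge1$. From now on,
$$n=K\ell,\qquad T=Ka_\ell,\qquad A_n=\{\fl{nx}:x\in A\}\quad\text{for }A\subset\R^d.$$
A limit with no subscript is taken as $K\to\infty$ and $\ell\to\infty$, with no relation between the two.

\begin{theorem}\label{th:cap}
There exists a constant $\sigma=\sigma(d,\beta)\in(0,\infty)$ for which the following holds. Let $\Omega$ be a cube or $\R^d$, and let $A,B\subset\Omega$ be disjoint, nonempty and compact.
\begin{enumerate}
\item We have
$$\lim K^{-d}\ln\PP\big(D_{\Omega_n}(A_n,B_n)\ge T\big)=-\sigma\Capa(A,B;\Omega).$$
\item Conditionally on $D_{\Omega_n}(A_n,B_n)\ge T$, the function
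$$g_A(x)=\min\big(T^{-1}D_{\Omega_n}(A_n,\fl{nx}),1\big)$$
converges in probability to $u_{A,B}$, uniformly on compact subsets of $\Omega$.
\item If $\Omega$ is a cube, then
$$\lim K^{-d}\ln\PP\big(\Diam(\Omega_n)\ge T\big)=-\sigma\inf_{x\ne y\in\Omega}\Capa(\{x\},\{y\};\Omega).$$
\end{enumerate}
\end{theorem}

The rates cover all levels which are large compared with $n^\theta$ and small compared with $n$. Indeed, such a level lies between $na_{\ell+1}/(\ell+1)$ and $na_\ell/\ell$ for some $\ell$ with $1\ll\ell\ll n$. The constant $\sigma$ is given by the variational formula \eqref{eq:sigma} below. As with $\theta$, we do not know its numerical value. For the scaling limit we obtain:

\begin{corollary}\label{cor:limit}
Let $A,B\subset\R^d$ be disjoint, nonempty and compact. Then
$$\lim_{t\to\infty}t^{-p}\ln\PP(\rho(A,B)\ge t)=-\sigma\Capa(A,B;\R^d).$$
\end{corollary}

\begin{proof}
Fix $K$ and let $t=K^{1-\theta}$. As $\ell\to\infty$, the variable $T^{-1}D(A_n,B_n)=K^{-1}\rho_\ell(KA,KB)$ converges in law to $\rho(A,B)/t$. Hence every limit point of $\PP(D(A_n,B_n)\ge T)$ lies between $\PP(\rho(A,B)>t)$ and $\PP(\rho(A,B)\ge t)$. Since $K^d=t^p$, Theorem \ref{th:cap}-(1) gives the upper bound for the first of these probabilities and the lower bound for the second. It remains to note that $\rho(A,B)\ge t$ implies $\rho(A,B)>t-1$.
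\end{proof}

\begin{example}~
\begin{enumerate}
\item Since $\theta=1-d/p$, Morrey's inequality on $\R^d$ reads
$$|u(x)-u(y)|\le C_*|x-y|^\theta\,\|\nabla u\|_{L^p(\R^d)}.$$
Let $C_*$ be the best constant. Then $\Capa(\{x\},\{y\};\R^d)=C_*^{-p}|x-y|^{-\theta p}$, and therefore
$$\ln\PP(\rho(x,y)\ge t|x-y|^\theta)=-(\sigma+o(1))(t/C_*)^p.$$
The limit in Theorem \ref{th:cap}-(2) is an extremal function for Morrey's inequality. These functions are studied in \cite{HS}.
\item Let $A=\{0\}$, let $B$ be the unit sphere, and let $\gamma=\frac{p-d}{p-1}=\frac{d\theta}{d-1+\theta}$. H\"older's inequality along rays shows that $u_{A,B}(x)=\min(|x|,1)^\gamma$ and that the capacity is $\gamma^{p-1}$ times the area of the sphere. Thus, under the conditioning, the distance from the origin grows with the exponent $\gamma>\theta$.
\end{enumerate}
\end{example}

The next result is an analogue for $\rho$ of L\'evy's modulus of continuity.

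\begin{corollary}\label{cor:levy}
Let $\omega(r)=\sup\{\rho(x,y):x,y\in[0,1]^d,\ |x-y|\le r\}$. Then
$$\lim_{r\to0}\frac{\omega(r)}{r^\theta(\ln(1/r))^{1/p}}=C_*\Big(\frac d\sigma\Big)^{1/p},\quad\text{almost surely}.$$
\end{corollary}

It is proved in Section \ref{sec:final}. Behind Theorem \ref{th:cap} lies a large deviation principle for the Lipschitz functions of the graph. Let $\Lip(\Lambda)$ be the random set of all $f:\Lambda\to\R$ such that $|f(x)-f(y)|\le1$ whenever $x,y\in\Lambda$ are joined by an edge. For a cube $\Omega$, let
$$\cL(\Omega)=\{x\mapsto T^{-1}f(\fl{nx}):f\in\Lip(\Omega_n)\}.$$
This is a random subset of the space of bounded Borel functions on $\Omega$, which we equip with the supremum norm.

\begin{theorem}\label{th:ldp}
Let $\Omega$ be a cube. Let $\cO$ be an open set of functions, and let $\cF$ be a closed set of functions, all of which vanish at some fixed point $x_0\in\Omega$. Then
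\begin{align}
\liminf K^{-d}\ln\PP(\cL(\Omega)\cap\cO\ne\emptyset)&\ge-\sigma\inf_{\cO}I_\Omega,\label{eq:open}\\
\limsup K^{-d}\ln\PP(\cL(\Omega)\cap\cF\ne\emptyset)&\le-\sigma\inf_{\cF}I_\Omega.\label{eq:closed}
\end{align}
\end{theorem}

We end the introduction by describing the proofs. For Theorem \ref{th:order} we bound a distance by its average over a family of paths of blocks which spreads evenly away from the endpoints, and then apply the exponential Markov inequality. This technique was used by Ben-Ari \cite{BA} for the lower tail of directed polymers. Here it yields a discrete Morrey inequality which, for exponents $q\in(d,p)$, is a contraction from one scale to the next. The contraction turns tightness into an exponential moment of order $q$, and one more application gives the exponent $p$.

The constant $\sigma$ is the least cost per unit volume of confining all metric balls of a given radius to parallel slabs of the same half-width. By Theorem \ref{th:known}-(3), the cost of imposing the slope $|\xi|$ in the direction of $\xi\in\R^d$ is then $\sigma|\xi|^p$. The lower bound \eqref{eq:open} follows by combining such events with the FKG inequality. For \eqref{eq:closed}, differentiability almost everywhere reduces the problem to affine functions. Patching and differentiation arguments of this general kind appear in \cite{BGS,V}. The scaling limit gives \eqref{eq:closed} only when $\ell\to\infty$ before $K\to\infty$. To remove this restriction we use the largest average gradient of a Lipschitz function on a block. This quantity is subadditive, much like the dual energy in stochastic homogenization \cite{AKM}, so an estimate for one large value of $K$ carries over to all larger values.

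\section{Proofs}

We first collect some notation and elementary facts. A \emph{box} is a product of $d$ finite intervals of integers. We write $|\cdot|$ also for the volume of a subset of $\R^d$ and for the cardinality of a finite set. An event is \emph{decreasing} if it is preserved when edges are removed. By the FKG inequality, decreasing events are positively correlated. Summing $J$, we see that for finite $\Lambda\subset\Z^d$ and $L\ge1$,
\begin{equation}\label{eq:nolong}
\PP(\text{there is no edge }\{x,y\}\text{ with }x\in\Lambda,\ |x-y|_\infty>L)\ge e^{-C|\Lambda|L^{-d}}.
\end{equation}

Let $Y(\Lambda)=1+\Diam(\Lambda)$. If $\Lambda$ is a connected union of boxes $\Lambda_i$, then a geodesic in $\Lambda$ has at most $Y(\Lambda_i)$ vertices in $\Lambda_i$. Therefore
\begin{equation}\label{eq:cover}
Y(\Lambda)\le\sum_iY(\Lambda_i).
\end{equation}

For a cube $S$, a function $u$ and $\delta>0$, define the event
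$$N(S,u,\delta)=\Big\{\sup_S|g-u|\le\delta\text{ for some }g\in\cL(S)\Big\}.$$
It is decreasing and depends only on the edges inside $S_n$. For finitely many disjoint cubes, the sets $\cL(S)$ are independent once $n$ is large. If $S\subset\Omega$, then restrictions of functions in $\cL(\Omega)$ belong to $\cL(S)$. We write $\osc_Sg=\sup_Sg-\inf_Sg$.

We use the following standard facts on $W^{1,p}$ of a cube for $p>d$; see \cite{EG}. Smooth functions are dense. The $\theta$-H\"older seminorm is bounded by a multiple of $\|\nabla u\|_{L^p}$. A continuous function in $W^{1,p}$ is differentiable almost everywhere, with derivative equal to its weak gradient. Finally, $I_\Omega$ is lower semicontinuous under uniform convergence of continuous functions.

\subsection{The Tail of the Diameter}

The goal of this subsection is the following estimate.

\begin{prop}\label{pr:diam}
Let $\Lambda$ be a box each of whose sides has between $k$ and $2k$ points, $k\in\N$. Then $\PP(Y(\Lambda)\ge tk^\theta)\le Ce^{-ct^p}$ for all $t>0$.
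\end{prop}

We need two lemmas. Fix $q=(d+p)/2$. For a translate $\Lambda$ of $Q_k$, let $Z(\Lambda)=(k^{-\theta}Y(\Lambda))^q$.

\begin{lemma}\label{lem:morrey}
There exists a constant $C_1$ such that for all $m,k\in\N$,
$$Z(Q_{mk})\le C_1m^{(1-\theta)q-d}\sum_{z\in Q_m}Z(kz+Q_k).$$
The terms of the sum are IID.
\end{lemma}

\begin{proof}
Let $Y_z=Y(kz+Q_k)$. For $w,v\in Q_m$, let $\Gamma(w,v)$ be the set of $z\in Q_m$ such that $z+[-\frac12,\frac12]^d$ meets the segment from $w$ to $v$. We claim that for all $w,z\in Q_m$,
\begin{equation}\label{eq:spread}
m^{-d}\,|\{v\in Q_m:z\in\Gamma(w,v)\}|\le C(1+|z-w|)^{1-d}.
\end{equation}
We may assume $|z-w|\ge\sqrt d$. If $z\in\Gamma(w,v)$, then $|w+s(v-w)-z|\le\sqrt d/2$ for some $s\in[0,1]$, and so $s|v-w|\ge|z-w|/2$. The distance from $v$ to the line through $w$ and $z$ is thus at most $\sqrt d/(2s)\le dm/|z-w|$. The last number is at least $1$, so there are at most $Cm(m/|z-w|)^{d-1}$ such points $v$. This proves \eqref{eq:spread}.

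Let $x\in kw+Q_k$ and $x'\in kw'+Q_k$. For every $v$, the blocks indexed by $\Gamma(w,v)\cup\Gamma(w',v)$ have a connected union which contains $x$ and $x'$. We apply \eqref{eq:cover} to this union and average over $v$. By \eqref{eq:spread} and H\"older's inequality,
$$Y(Q_{mk})\le C\max_{w\in Q_m}\sum_{z\in Q_m}\frac{Y_z}{(1+|z-w|)^{d-1}}\le Cm^{1-d/q}\Big(\sum_{z\in Q_m}Y_z^q\Big)^{1/q}.$$
In the last step we used $(d-1)\frac q{q-1}<d$, which holds because $q>d$. Raise this to the power $q$ and divide by $(mk)^{\theta q}$. The $Y_z$ are independent because they depend on disjoint sets of edges.
\end{proof}

\begin{lemma}\label{lem:expmom}
There exists $\lambda_0>0$ such that $\EE e^{\lambda_0Z(Q_k)}\le3$ whenever $k$ is a power of $2$.
\end{lemma}

\begin{proof}
In this proof $k$ and $m$ are powers of $2$. Since $q<p$, we can fix $m\ge2$ with $C_1m^{(1-\theta)q-d}\le\frac12$. By Theorem \ref{th:known}-(1), there is $M>0$ such that $\PP(Z(Q_k)>M)\le3^{-m^d}$ for all $k$.

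Given $k_0$, let $\lambda>0$ solve $\max_{k\le k_0}\EE e^{\lambda Z(Q_k)}=3$, and let $k$ attain the maximum. A solution exists because $0<Z(Q_k)\le k^q$. It suffices to bound $\lambda$ from below, uniformly in $k_0$. If $k<m$, then $3\le e^{\lambda m^q}$. If $k\ge m$, then Lemma \ref{lem:morrey} gives
$$\EE e^{2\lambda Z(Q_k)}\le\big(\EE e^{\lambda Z(Q_{k/m})}\big)^{m^d}\le3^{m^d}.$$
By the Cauchy--Schwarz inequality,
$$3=\EE e^{\lambda Z(Q_k)}\le e^{\lambda M}+\big(3^{m^d}\,\PP(Z(Q_k)>M)\big)^{1/2}\le e^{\lambda M}+1.$$
In both cases $\lambda\ge\min(m^{-q},M^{-1}\ln2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:diam}]
Let $k'$ be the largest power of $2$ not exceeding $k$. The box $\Lambda$ is a union of at most $4^d$ translates of $Q_{k'}$. By \eqref{eq:cover}, we may therefore assume that $\Lambda=Q_k$ and that $k$ is a power of $2$.

Fix $c_0\in(0,1]$ with $\lambda_0/(C_1c_0^q)\ge1+\ln3$. We may assume $t\ge1/c_0$ and, since $Y(Q_k)\le k$, also $t\le k^{1-\theta}$. Let $m$ be the largest power of $2$ with $m^{1-\theta}\le c_0t$. Then $m$ divides $k$. If $Z(Q_k)\ge t^q$, then by Lemma \ref{lem:morrey} a sum of $m^d$ independent copies of $Z(Q_{k/m})$ is at least $m^d/(C_1c_0^q)$. By Lemma \ref{lem:expmom} and the Markov inequality, this has probability at most
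$$3^{m^d}e^{-(1+\ln3)m^d}=e^{-m^d}\le\exp(-2^{-d}(c_0t)^p).\qedhere$$
\end{proof}

We record the form in which the proposition is used later. Let $S$ be a cube of side $r\ge1/n$. Each side of $S_n$ has $\fl{nr}+1$ or $\fl{nr}+2$ points, and $T\ge cK^{1-\theta}n^\theta$. Hence, for all $K$, $\ell$ and $h>0$,
\begin{equation}\label{eq:osc}
\begin{split}
\PP\big(\osc_Sg\ge h\text{ for some }g\in\cL(S)\big)&=\PP(\Diam(S_n)\ge hT)\\
&\le C\exp(-cK^dh^pr^{d-p}).
\end{split}
\end{equation}

\subsection{Lower Bound}

We start with the definition of $\sigma$. A \emph{pattern} is a tuple $\pi=(U,\zeta,w,R,H)$, where $U$ is the image of a cube under an isometry of $\R^d$, $\zeta$ is a unit vector, and $w,R,H>0$. Let
$$\cC_\pi=\{z\in\R^d:|\zeta\cdot z|\le w,\ |z|\le R\}.$$
A pseudometric \emph{obeys} $\pi$ if the distance from $x$ to $y$ is at least $H$ for all $x\in U$ and $y\notin x+\cC_\pi$. This condition is closed under local uniform convergence. The \emph{cost} and the \emph{slope} of $\pi$ are
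$$b(\pi)=-|U|^{-1}\ln\PP(\rho\text{ obeys }\pi),\qquad s(\pi)=H/w,$$
and we define
\begin{equation}\label{eq:sigma}
\sigma=\inf_\pi\frac{b(\pi)}{s(\pi)^p}.
\end{equation}

By Theorem \ref{th:known}-(2), there are $H>0$ and a cube $U\subset[-1,1]^d$ centered at $0$ such that, with positive probability, $\rho(0,\R^d\setminus[-1,1]^d)\ge2H$ and $\sup_{x\in U}\rho(0,x)\le H$. On this event $\rho$ obeys $(U,\zeta,2\sqrt d,2\sqrt d,H)$. Thus $\sigma<\infty$.

Suppose that we apply a similarity of ratio $\lambda$ to $U$, apply its linear part to $\cC_\pi$, and replace $H$ by $\lambda^\theta H$. By Theorem \ref{th:known}-(3), the cost is multiplied by $\lambda^{-d}$, while the slope is multiplied by $\lambda^{\theta-1}$. Hence the direction $\zeta$ and the slope of a pattern can be prescribed without changing $b/s^p$ or $R/w$.

For a cube $\Omega$, a function $u\in C^1(\R^d)$ and $\epsilon>0$, let $G(\Omega,u,\epsilon)$ be the event that
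$$D_{\Omega_n}(x,y)\ge T\big(|u(y/n)-u(x/n)|-\epsilon\big)\quad\text{for all }x,y\in\Omega_n.$$
We will prove:

\begin{prop}\label{pr:lower}
$\liminf K^{-d}\ln\PP(G(\Omega,u,\epsilon))\ge-\sigma I_\Omega(u)$.
\end{prop}

Take $\Omega=[0,1]^d$, $u(x)=2x_1$ and $\epsilon=\frac12$. For large $n$ the event implies $\Diam(\Omega_n)\ge T$, so the proposition and \eqref{eq:osc} show that $\sigma>0$.

The following lemma transfers a pattern to the lattice and repeats it.

\begin{lemma}\label{lem:transfer}
Let $\pi$ be a pattern of finite cost, $S$ a cube and $\eta\in(0,1)$. Let $F(S,\pi,\eta)$ be the decreasing event that
$$y-x\in\ell\,\cC_\pi\quad\text{whenever }x\in S_n,\ y\in\Z^d\text{ and }D(x,y)\le(1-\eta)Ha_\ell.$$
Then $\liminf K^{-d}\ln\PP(F(S,\pi,\eta))\ge-b(\pi)|S|$.
\end{lemma}

\begin{proof}
Fix $L\ge1$. For $v\in\Z^d$, let $F_v$ be the event that $D(x,y)>(1-\eta)Ha_\ell$ for all lattice points $x\in v+\ell U$ and $y\notin x+\ell\,\cC_\pi$ with $|y-x|_\infty\le(R+L)\ell$. These events are decreasing and have equal probabilities. The event $F_0$ occurs if, on a certain fixed compact set, $\rho_\ell$ is uniformly closer than $\eta H$ to a pseudometric obeying $\pi$. By Theorem \ref{th:known}-(2),
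$$\liminf_{\ell\to\infty}\PP(F_0)\ge e^{-b(\pi)|U|}.$$

Move each face of $\ell U$ inward by $\sqrt d$ and tile $\R^d$ with translates of the resulting set. Each tile is contained in $v+\ell U$ for some $v\in\Z^d$. It follows that $S_n\subset\bigcup_{v\in V}(v+\ell U)$ for a set $V\subset\Z^d$ with $|V|\le(1+o(1))K^d|S|/|U|$.

Let $F'$ be the event that there is no edge $\{x,y\}$ with $x$ within distance $R\ell$ of $S_n$ and $|x-y|_\infty>L\ell$. By \eqref{eq:nolong}, $\PP(F')\ge\exp(-C|S|K^dL^{-d})$ for large $K$.

Suppose that $F'$ and all $F_v$, $v\in V$, occur, and consider a path from $x\in S_n$ which leaves $x+\ell\,\cC_\pi$. Its first vertex $y$ outside this set satisfies $|y-x|_\infty\le(R+L)\ell$, so the path has more than $(1-\eta)Ha_\ell$ steps. Thus $F(S,\pi,\eta)$ occurs. By the FKG inequality, the lower limit in the lemma is at least $-(b(\pi)+CL^{-d})|S|$. Now let $L\to\infty$.
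\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:lower}]
Let $\eta\in(0,\frac12)$ and choose a pattern $\pi$ with $b(\pi)\le(\sigma+\eta)s(\pi)^p$. Divide $\Omega$ into congruent cubes $S_i$, and let $\xi_i$ be the value of $\nabla u$ at the center of $S_i$. We take the cubes so small that $|\nabla u-\xi_i|\le\eta w/R$ on the concentric cube of twice the side, and that
$$\sum_i|S_i|(|\xi_i|+\eta)^p\le\int_\Omega(|\nabla u|+\eta)^p\,dx+\eta.$$
Transform $\pi$ into patterns $\pi_i=(U_i,\zeta_i,w_i,R_i,H_i)$ with
$$\xi_i=|\xi_i|\zeta_i,\qquad\frac{H_i}{w_i}=\frac{|\xi_i|+\eta}{1-2\eta},\qquad\frac{R_i}{w_i}=\frac Rw,\qquad b(\pi_i)\le(\sigma+\eta)s(\pi_i)^p.$$
Let $j_i=\fl{(1-\eta)H_ia_\ell}$, and suppose that all the events $F(S_i,\pi_i,\eta)$ occur. If $x\in(S_i)_n$ and $D(x,y)\le j_i$, then $y-x\in\ell\,\cC_{\pi_i}$. For large $K$ and $\ell$, the mean value theorem gives
\begin{equation}\label{eq:piece}
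T|u(y/n)-u(x/n)|\le\frac Tn\Big(|\xi_i|w_i\ell+\frac{\eta w}RR_i\ell\Big)=(1-2\eta)H_ia_\ell\le j_i.
\end{equation}

Now take any path in $\Omega_n$, from $x$ to $y$, say. Cut it successively into pieces, giving $j_i$ steps to a piece which starts in $(S_i)_n$; the last piece may be shorter. Summing \eqref{eq:piece} over the pieces, we find that $T|u(y/n)-u(x/n)|$ is at most the length of the path plus $\max_ij_i$. Since $\max_ij_i=O(T/K)$, the event $G(\Omega,u,\epsilon)$ occurs when $K$ and $\ell$ are large. By Lemma \ref{lem:transfer} and the FKG inequality,
$$\liminf K^{-d}\ln\PP(G(\Omega,u,\epsilon))\ge-\frac{\sigma+\eta}{(1-2\eta)^p}\Big(\int_\Omega(|\nabla u|+\eta)^p\,dx+\eta\Big).$$
Letting $\eta\to0$ completes the proof.
\end{proof}

We also need a cruder bound, valid for all values of the parameters.

\begin{lemma}\label{lem:crude}
Let $r\ge1$ and $r^\theta\le h\le r$. With probability at least $\exp(-C(h/r^\theta)^p)$, we have $D(x,y)\ge h$ for all $x,y\in\Z^d$ with $|x|_\infty\le r$ and $|y-x|_\infty\ge r$.
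\end{lemma}

\begin{proof}
Fix a pattern $\pi$ of finite cost. Let $F=F([-2,2]^d,\pi,\frac12)$ and $j=\fl{Ha_\ell/2}$. By Lemma \ref{lem:transfer}, there is an integer $K_1\ge2R$ such that $\PP(F)\ge e^{-CK^d}$ and $j\ge c\ell^\theta$ for all $K,\ell\ge K_1$.

Suppose that $K,\ell\ge K_1$, that $K\ell=r$ and that $F$ occurs. Take a path from $x$ to $y$, stop it at its first vertex $y'$ with $|y'-x|_\infty\ge r$, and cut it into pieces of $j$ steps, the last one possibly shorter. Each piece starts in $[-2r,2r]^d$, and therefore moves by at most $R\ell$. So there are at least $K/R$ pieces, and for some constant $c_1>0$,
$$D(x,y)\ge(K/R-1)j\ge c_1K^{1-\theta}r^\theta.$$

Fix $C_2\ge K_1$ with $c_1C_2^{1-\theta}\ge1$. Let $K'=C_2(h/r^\theta)^{1/(1-\theta)}$ and $\ell=\fl{r/K'}$. If $\ell\ge K_1$, then $K=r/\ell$ lies in $[K',2K']$, and the lemma follows from the above. If $\ell<K_1$, then $r\le K_1K'$, so that $r^d\le C(h/r^\theta)^p$. In this case we use \eqref{eq:nolong} with $\Lambda=[-2r,2r]^d\cap\Z^d$ and $L=1$. On that event, $D(x,y)\ge r\ge h$.
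\end{proof}

\subsection{Upper Bound}

For a family of events $E$ depending on $K$ and $\ell$, define two rates:
$$\cR(E)=-\limsup_{K,\ell\to\infty}K^{-d}\ln\PP(E),\qquad\cR_*(E)=-\limsup_{K\to\infty}\limsup_{\ell\to\infty}K^{-d}\ln\PP(E).$$
We have $\cR_*\ge\cR$. For each of the two, the rate of a finite union is the minimum of the rates, and the rate of a finite intersection of independent events is at least the sum of the rates. In this notation \eqref{eq:closed} reads as follows.

\begin{prop}\label{pr:upper}
For $\Omega$ and $\cF$ as in Theorem \ref{th:ldp},
$$\cR(\cL(\Omega)\cap\cF\ne\emptyset)\ge\sigma\inf_{\cF}I_\Omega.$$
\end{prop}

Let $\cR'$ be one of the two rates. We say that $\cR'$ satisfies the \emph{affine bound} if for every $\xi\in\R^d$ and $\epsilon>0$ there is $\delta=\delta(\xi,\epsilon)>0$ such that
$$\cR'(N(S,u,\delta r))\ge(\sigma|\xi|^p-\epsilon)r^d$$
for every $r>0$, every cube $S$ of side $r$ and every affine function $u$ with gradient $\xi$. The case $\xi=0$ is trivial. We prove the affine bound for $\cR_*$, deduce the proposition for $\cR_*$, and use the result to prove the affine bound for $\cR$.

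\begin{lemma}\label{lem:affine*}
The rate $\cR_*$ satisfies the affine bound.
\end{lemma}

\begin{proof}
Let $\xi\ne0$ and $\eta\in(0,\frac1{10})$, and put $\delta=\eta^3$ and $h=\eta^2r$. Let $E$ be the event that $D(v,v')\ge hT$ for all $v\in S_n$ and $v'\in\Z^d$ with $|v'-v|_\infty\ge\eta rn$. For large $K$, the box $S_n$ is covered by at most $C\eta^{-d}$ lattice translates of $[-\eta rn,\eta rn]^d$, and $(\eta rn)^\theta\le hT\le\eta rn$. By Lemma \ref{lem:crude} and the FKG inequality,
$$\PP(E)\ge\exp\big(-C\eta^{-d}(hT)^p(\eta rn)^{-\theta p}\big)\ge\exp(-C\eta^pr^dK^d).$$

Let $S'$ be the cube concentric with $S$ of side $(1-4\eta)r$, and assume $\eta rn\ge1$. Suppose that $E$ occurs and that $g\in\cL(S)$ satisfies $\sup_S|g-u|\le\delta r$. Let $x\in S'$ and $y\in\R^d$ be such that $D(\fl{nx},\fl{ny})<hT$. By the definition of $E$, a geodesic between these two vertices stays in $S_n$, and $|y-x|_\infty\le2\eta r$. Hence $y\in S$ and $|g(y)-g(x)|<h$, which gives
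$$|\xi\cdot(y-x)|\le h+2\delta r=(1+2\eta)h.$$
This shows that on $E\cap N(S,u,\delta r)$ the pseudometric $\rho_\ell$ obeys the pattern
$$\pi=\Big(KS',\ \frac\xi{|\xi|},\ \frac{(1+2\eta)hK}{|\xi|},\ 2\sqrt d\,\eta rK,\ hK\Big).$$
The pattern does not depend on $\ell$, and its slope is $|\xi|/(1+2\eta)$. Obeying $\pi$ is a closed condition, so the FKG inequality, Theorem \ref{th:known}-(2) and \eqref{eq:sigma} give
$$\limsup_{\ell\to\infty}\PP(E)\,\PP(N(S,u,\delta r))\le\PP(\rho\text{ obeys }\pi)\le\exp(-\sigma s(\pi)^pK^d|S'|).$$
Therefore
$$\cR_*(N(S,u,\delta r))\ge\Big(\sigma|\xi|^p\frac{(1-4\eta)^d}{(1+2\eta)^p}-C\eta^p\Big)r^d.$$
It remains to choose $\eta$ small, depending on $\xi$ and $\epsilon$.
\end{proof}

To pass to general functions we need exponential tightness. It follows from \eqref{eq:osc} by a routine argument, which we give in the appendix.

\begin{lemma}\label{lem:tight}
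Let $\Omega$ be a cube, $x_0\in\Omega$ and $M>0$. There is a compact set $\cK\subset C(\Omega)$ such that for every $\delta>0$,
$$\cR\big(\text{some }g\in\cL(\Omega)\text{ with }g(x_0)=0\text{ is at distance more than }\delta\text{ from }\cK\big)\ge M.$$
\end{lemma}

\begin{lemma}\label{lem:general}
Let $\cR'$ be $\cR$ or $\cR_*$. If $\cR'$ satisfies the affine bound, then Proposition \ref{pr:upper} holds with $\cR'$ in place of $\cR$.
\end{lemma}

\begin{proof}
We first show that for every $u\in C(\Omega)$,
\begin{equation}\label{eq:local}
\sup_{\delta>0}\cR'(N(\Omega,u,\delta))\ge\sigma I_\Omega(u).
\end{equation}

Suppose that $I_\Omega(u)<\infty$, and let $\epsilon>0$. Almost every $x\in\Omega$ is an interior point, a point of differentiability of $u$ and a Lebesgue point of $|\nabla u|^p$. For such $x$, let $\xi=\nabla u(x)$ and let $u_x$ be the affine function tangent to $u$ at $x$. Every cube $S$ centered at $x$ with sufficiently small side $r$ satisfies
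$$S\subset\Omega,\qquad\sup_S|u-u_x|\le\tfrac12\delta(\xi,\epsilon)r,\qquad I_S(u)\le(|\xi|^p+\epsilon)r^d.$$
By Vitali's covering theorem, there are finitely many disjoint cubes $S_i$ of this kind, with data $x_i,\xi_i,r_i$, such that $\sum_iI_{S_i}(u)\ge I_\Omega(u)-\epsilon$. For small $\delta$, the event $N(\Omega,u,\delta)$ implies each of the events $N(S_i,u_{x_i},\delta(\xi_i,\epsilon)r_i)$, and these are independent for large $n$. Hence
$$\cR'(N(\Omega,u,\delta))\ge\sum_i(\sigma|\xi_i|^p-\epsilon)r_i^d\ge\sigma(I_\Omega(u)-\epsilon)-(1+\sigma)\epsilon|\Omega|,$$
and \eqref{eq:local} follows.

Suppose next that $I_\Omega(u)=\infty$. Divide $\Omega$ into $m^d$ congruent cubes $S$, of side $r$, and let $\Sigma_m=\sum_Sr^{d-p}(\osc_Su)^p$. The multilinear interpolations of $u$ on these grids converge uniformly to $u$, and the value of $I_\Omega$ on them is at most $C\Sigma_m$. By lower semicontinuity, $\Sigma_m\to\infty$. The cubes can be split into $2^d$ classes, each consisting of disjoint cubes, and one class contributes at least $2^{-d}\Sigma_m$ to the sum. If $\delta$ is small and $\sup_\Omega|g-u|\le\delta$, then $\osc_Sg\ge\frac12\osc_Su$ for every $S$. By \eqref{eq:osc} and independence, $\cR'(N(\Omega,u,\delta))\ge c\Sigma_m$. Since $m$ is arbitrary, \eqref{eq:local} holds in this case too.

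Now let $0<M<\sigma\inf_\cF I_\Omega$; if there is no such $M$, there is nothing to prove. Take $\cK$ from Lemma \ref{lem:tight}. By \eqref{eq:local}, and because $\cF$ is closed, each $u\in\cK$ has a radius $\delta_u>0$ such that either $\cR'(N(\Omega,u,2\delta_u))\ge M$, or the closed ball of radius $2\delta_u$ about $u$ misses $\cF$. Cover $\cK$ by finitely many balls of radii $\delta_u$ about points $u\in\cK$, and let $\delta$ be the smallest of these radii. If $\cL(\Omega)$ meets $\cF$, then either the event of Lemma \ref{lem:tight} occurs, or $N(\Omega,u,2\delta_u)$ occurs for one of the finitely many centers of the first type. All these events have rate at least $M$.
\end{proof}

\begin{lemma}\label{lem:affine}
The rate $\cR$ satisfies the affine bound.
\end{lemma}

\begin{proof}
Let $\xi\ne0$ and $\epsilon>0$. Put $\lambda=\sigma p|\xi|^{p-1}$, so that
$$\psi:=\sup_{x\ge0}(\lambda x-\sigma x^p)=\lambda|\xi|-\sigma|\xi|^p.$$

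We begin with a single block. Let $\Omega=[0,1]^d$, let $\nu$ be its outer normal, and define
$$\mu(g)=\int_{\partial\Omega}g\,\nu\in\R^d,\qquad X=\sup_{g\in\cL(\Omega)}|\mu(g)|.$$
When $d=1$ this means $\mu(g)=g(1)-g(0)$. The map $\mu$ is linear, and $|\mu(g)|\le\sqrt d\,\osc_\Omega g$. If $I_\Omega(u)<\infty$, then $\mu(u)=\int_\Omega\nabla u$, and so $I_\Omega(u)\ge|\mu(u)|^p$. Lemmas \ref{lem:affine*} and \ref{lem:general}, applied to $\cF=\{g:g(0)=0,\ |\mu(g)|\ge x\}$, give $\cR_*(X>x)\ge\sigma x^p$ for all $x\ge0$. For $\eta>0$ we have
$$\EE e^{\lambda K^dX}\le1+\sum_{i\ge0}e^{\lambda K^d(i+1)\eta}\,\PP(X>i\eta).$$
By \eqref{eq:osc}, $\PP(X>x)\le C\exp(-cK^dx^p)$. As $p>1$, the terms beyond some fixed index have a sum which is bounded uniformly in $K$ and $\ell$. Applying the bound on $\cR_*$ to the remaining terms and letting $\eta\to0$, we get
$$\limsup_{K\to\infty}\limsup_{\ell\to\infty}K^{-d}\ln\EE e^{\lambda K^dX}\le\psi.$$
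We can therefore fix an integer $K_0$ such that the variable $X_0$, defined as $X$ with the parameters $K_0$ and $\ell$, satisfies
\begin{equation}\label{eq:block}
\EE e^{\lambda K_0^dX_0}\le e^{K_0^d(\psi+\epsilon/2)}\quad\text{for all large }\ell.
\end{equation}
Let $\alpha=a_\ell/\ell=T/n$ and $k=K_0\ell+1$. Write $\partial f(v)=(f(v+e_i)-f(v))_{i=1}^d$ for the discrete gradient, where $e_1,\dots,e_d$ are the coordinate vectors. Telescoping along coordinate lines shows that
\begin{equation}\label{eq:X0}
X_0=\frac1{\alpha(k-1)^d}\sup_{f\in\Lip(Q_k)}\Big|\sum_{v\in Q_{k-1}}\partial f(v)\Big|.
\end{equation}

We now let $K$ be arbitrary. Put $\delta=\epsilon/(8\sqrt d\,\lambda)$, let $S$ be a cube of side $r$, and let $u$ be affine with gradient $\xi$. Let $j=\fl{(nr-2)/k}$, and choose a translate $\Lambda$ of $Q_{jk}$ with $\Lambda+\{0,1\}^d\subset nS$. As $K,\ell\to\infty$,
\begin{equation}\label{eq:ratios}
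\frac{jk}{nr}\to1,\qquad\frac{jK_0}{Kr}\to1,\qquad\alpha k\to\infty.
\end{equation}
On $N(S,u,\delta r)$ there is $f\in\Lip(S_n)$ with $|f(v)-Tu(v/n)|\le\delta\alpha nr$ at all lattice points of $nS$. The function $Tu(\cdot/n)$ has discrete gradient $\alpha\xi$. Telescoping again, we obtain for large $K$ and $\ell$
$$\Big|\sum_{v\in\Lambda}\partial f(v)\Big|\ge\alpha(jk)^d|\xi|-2\sqrt d\,\delta\alpha nr\,(jk)^{d-1}\ge\alpha(jk)^d\big(|\xi|-3\sqrt d\,\delta\big).$$
On the other hand, $\Lambda$ is the disjoint union of $j^d$ translates of $Q_k$. Let $X_1,\dots,X_{j^d}$ be the corresponding translates of \eqref{eq:X0}. They are independent copies of $X_0$. Since $|\partial f|\le\sqrt d$ and $|Q_k\setminus Q_{k-1}|\le dk^{d-1}$,
$$\Big|\sum_{v\in\Lambda}\partial f(v)\Big|\le\alpha k^d\sum_{i=1}^{j^d}\Big(X_i+\frac{d^{3/2}}{\alpha k}\Big).$$
By \eqref{eq:ratios}, for large $K$ and $\ell$ the event $N(S,u,\delta r)$ thus implies $\sum_iX_i\ge j^d(|\xi|-4\sqrt d\,\delta)$. The Markov inequality and \eqref{eq:block} give
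\begin{align*}
\PP(N(S,u,\delta r))&\le\exp\Big(-(jK_0)^d\big(\lambda|\xi|-4\sqrt d\,\lambda\delta-\psi-\tfrac\epsilon2\big)\Big)\\
&=\exp\big(-(jK_0)^d(\sigma|\xi|^p-\epsilon)\big).
\end{align*}
The second limit in \eqref{eq:ratios} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:upper}]
Combine Lemma \ref{lem:affine} with Lemma \ref{lem:general}.
\end{proof}

\subsection{Proofs of Theorems \ref{th:order}, \ref{th:cap} and \ref{th:ldp} and of Corollary \ref{cor:levy}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:order}]
The first inequality is Lemma \ref{lem:crude} with $r=n$ and $h=tn^\theta$. The second holds because $0$ and $x$ lie in a common translate of $Q_{n+1}$. The third follows from Proposition \ref{pr:diam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ldp}]
In view of Proposition \ref{pr:upper}, only \eqref{eq:open} remains. By density and Morrey's inequality, the infimum over $\cO$ may be restricted to functions $u$ which extend to $C^1(\R^d)$. For such $u$, the function
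$$f(y)=\min_{x\in\Omega_n}\big(Tu(x/n)+D_{\Omega_n}(x,y)\big)$$
belongs to $\Lip(\Omega_n)$. On $G(\Omega,u,\epsilon)$ it satisfies $|T^{-1}f(y)-u(y/n)|\le\epsilon$ for all $y\in\Omega_n$. For small $\epsilon$ and large $n$, it follows that $T^{-1}f(\fl{n\,\cdot\,})\in\cO$. Now apply Proposition \ref{pr:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cap}]
We write $\Capa$ for $\Capa(A,B;\Omega)$ and $E$ for the event in part (1).

\emph{Upper bounds.} If $\Omega$ is a cube, let $\Omega^j=\Omega$ for all $j$. If $\Omega=\R^d$, let $\Omega^j=[-j,j]^d$. Fix a cube $S\subset\Omega$ and $\epsilon\ge0$. For large $j$, let $\cF^j$ be the closed set of functions $g$ on $\Omega^j$ satisfying
\begin{equation}\label{eq:constraints}
g=0\text{ on }A,\qquad g=1\text{ on }B,\qquad\sup_S|g-u_{A,B}|\ge\epsilon.
\end{equation}
The numbers $\inf_{\cF^j}I_{\Omega^j}$ are non-decreasing in $j$; call their limit $b_\epsilon$. The restriction of $g_A$ to $\Omega^j$ belongs to $\cL(\Omega^j)$, and on $E$ it satisfies the first two conditions in \eqref{eq:constraints}. By Proposition \ref{pr:upper},
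\begin{equation}\label{eq:shape}
\cR\Big(E\cap\Big\{\sup_S|g_A-u_{A,B}|\ge\epsilon\Big\}\Big)\ge\sigma b_\epsilon.
\end{equation}
Suppose that $b_\epsilon<\infty$, and take $u_j\in\cF^j$ with $I_{\Omega^j}(u_j)\to b_\epsilon$. By Morrey's inequality and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly on $\Omega$. The limit $u$ satisfies \eqref{eq:constraints} and $I_\Omega(u)\le b_\epsilon$. Hence $b_0\ge\Capa$ and, by uniqueness of the minimizer, $b_\epsilon>\Capa$ for $\epsilon>0$. With $\epsilon=0$, \eqref{eq:shape} is the upper bound in part (1). With $\epsilon>0$, it shows that part (2) follows from part (1).

\emph{Lower bound in a cube.} Apply \eqref{eq:open} to $\cO=\{g:\inf_Bg-\sup_Ag>1\}$. If $\cL(\Omega)$ meets $\cO$, then $E$ occurs, and $\cO$ contains $(1+\eta)u_{A,B}$ for every $\eta>0$.

\emph{Lower bound in $\R^d$.} Let $\eta>0$. Let $\chi$ be a smooth, compactly supported function with values in $[0,1]$ which equals $1$ near the origin. Multiplying $u_{A,B}$ by $\chi(\cdot/L)$ increases the $L^p$ norm of the gradient by at most $O(L^{d/p-1})$, which tends to $0$ as $L\to\infty$. After mollifying and multiplying by a constant slightly larger than $1$, we obtain a compactly supported $u\in C^1(\R^d)$ and $\epsilon>0$ with
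$$\min_Bu-\max_Au\ge1+3\epsilon,\qquad I_{\R^d}(u)<(1+\eta)\Capa.$$
Let $S$ be a cube containing all points within distance $1$ of $A$, $B$ or the support of $u$. Let $V=\{v\in\Z^d:u(v/n)\ne0\}$, and define
\begin{equation}\label{eq:E'}
E'=G(S,u,\epsilon)\cap\{\text{no edge joins }V\text{ to }\Z^d\setminus S_n\}.
\end{equation}
The two events are independent, and by \eqref{eq:nolong} the probability of the second is bounded away from $0$ for large $n$. By Proposition \ref{pr:lower},
\begin{equation}\label{eq:PE'}
\PP(E')\ge\exp\big(-(1+\eta)\sigma K^d\Capa\big)\quad\text{for all large }K\text{ and }\ell.
\end{equation}

It remains to check that $E'\subset E$ for large $n$. Consider a path from $x\in A_n$ to $y\in B_n$. We have $u(y/n)-u(x/n)\ge1+2\epsilon$, so on $E'$ the path has at least $T$ steps if it stays in $S_n$. If it does not, consider its part before the first exit from $S_n$ and its part after the last entrance. The former ends, and the latter starts, at a vertex outside $V$. Together they have at least $T(|u(x/n)|+|u(y/n)|-2\epsilon)\ge T$ steps.

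\emph{The diameter.} The lower bound in part (3) follows from part (1) for pairs of points. For the upper bound, fix $x_0\in\Omega$ and apply Proposition \ref{pr:upper} to $\cF=\{g:g(x_0)=0,\ \osc_\Omega g\ge1\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:levy}]
Let $\kappa=\sigma\Capa(\{0\},\{e_1\};\R^d)=\sigma C_*^{-p}$ and
$$\varphi(r)=r^\theta\Big(\frac d\kappa\ln\frac1r\Big)^{1/p}.$$
We have to show that $\omega(r)/\varphi(r)\to1$. Fix $\eta\in(0,1)$.

For the upper bound, note that by Proposition \ref{pr:diam} and Theorem \ref{th:known}, every cube $S$ of side $h$ satisfies
$$\PP\Big(\sup_{x,y\in S}\rho(x,y)>th^\theta\Big)\le Ce^{-ct^p}.$$
Cover $[0,1]^d$ by a grid of cubes of side $\eta r$. There is a constant $C_3$, independent of $\eta$, such that outside an event of probability $O_\eta(r)$ all these cubes have $\rho$-diameter at most $C_3\eta^\theta\varphi(r)$. There are $O_\eta(r^{-d})$ pairs of grid points at Euclidean distance at most $(1+2\sqrt d\,\eta)r$. By Corollary \ref{cor:limit} and Theorem \ref{th:known}-(3), the $\rho$-distance of any one pair exceeds $(1+2\sqrt d\,\eta)^\theta(1+\eta)^{1/p}\varphi(r)$ with probability at most $r^{(1+\eta)d+o(1)}$. By the triangle inequality,
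\begin{equation}\label{eq:levyup}
\omega(r)\le\big((1+2\sqrt d\,\eta)^\theta(1+\eta)^{1/p}+2C_3\eta^\theta\big)\varphi(r),
\end{equation}
outside an event whose probability is at most a positive power of $r$, for small $r$.

For the lower bound, take $A=\{0\}$, $B=\{e_1\}$, and let $S$, $V$ and $E'$ be as in \eqref{eq:E'}. In the rest of the proof constants may depend on $\eta$. Fix an integer $L$ larger than twice the side of $S$. Let $K$ and $m$ be integers, and for $z\in Q_m$ let $E'_z$ be the translate of $E'$ by $Lnz$. For $z\ne z'$, the only edges on which both $E'_z$ and $E'_{z'}$ depend are those between $V+Lnz$ and $V+Lnz'$, and both events require these edges to be absent. Dividing by the probability of their absence, we find
$$\PP(E'_z\cap E'_{z'})\le\PP(E')^2\exp(C|z-z'|^{-2d}).$$
The number of events $E'_z$ which occur thus has mean $m^d\PP(E')$ and variance at most $Cm^d\PP(E')$. On $E'_z$ we have $D(Lnz,Lnz+ne_1)\ge T$. We apply Chebyshev's inequality and \eqref{eq:PE'}, and let $\ell\to\infty$. For all large $K$ and all $m$, this gives
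$$\PP\Big(\max_{z\in Q_m}\rho(Lz,Lz+e_1)<K^{1-\theta}\Big)\le Cm^{-d}e^{(1+\eta)\kappa K^d}.$$
Take $m=\fl{1/(Lr)}$ and $K=\fl{((1-\eta)\frac d\kappa\ln\frac1r)^{1/d}}$, and dilate space by the factor $r$. All the points involved then lie in $[0,1]^d$, and we obtain
\begin{equation}\label{eq:levylow}
\omega(r)\ge r^\theta K^{1-\theta}=\big((1-\eta)^{1/p}+o(1)\big)\varphi(r),
\end{equation}
outside an event of probability at most $Cr^{\eta^2d}$.

By the Borel--Cantelli lemma, almost surely \eqref{eq:levyup} and \eqref{eq:levylow} hold for $r=(1-\eta)^j$ and all large $j$. The function $\omega$ is monotone, and the ratio of consecutive values of $\varphi$ along this sequence tends to $(1-\eta)^\theta$. Letting $\eta\to0$ along a sequence completes the proof.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:tight}]
Let $r$ be the side of $\Omega$, and assume $nr\ge1$. For every $j\ge0$ with $2^{-j}r\ge1/n$, divide $\Omega$ into $2^{jd}$ cubes of side $2^{-j}r$, which we call cubes of level $j$. Let $E$ be the event that $\osc_Sg\ge L2^{-j\theta/2}$ for some $g\in\cL(\Omega)$, some such $j$ and some cube $S$ of level $j$. By \eqref{eq:osc},
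$$\PP(E)\le C\sum_{j\ge0}2^{jd}\exp\big(-cK^dL^pr^{-\theta p}2^{j\theta p/2}\big).$$
We fix $L$ so large that $\cR(E)\ge M$.

Suppose that $E$ does not occur, and let $g\in\cL(\Omega)$ with $g(x_0)=0$. For $x,y\in\Omega$, take the largest $j$ with $2^{-j}r\ge\max(|x-y|_\infty,1/n)$. Then $x$ and $y$ lie in two cubes of level $j$ which intersect, and so
$$|g(x)-g(y)|\le2L2^{-j\theta/2}\le L'\big(|x-y|^{\theta/2}+n^{-\theta/2}\big),$$
where $L'$ depends only on $L$, $r$ and $\theta$. Consequently, the function
$$\tilde g(x)=\inf_{y\in\Omega}\big(g(y)+L'|x-y|^{\theta/2}\big)$$
satisfies $g-L'n^{-\theta/2}\le\tilde g\le g$. It belongs to
$$\cK=\big\{u:|u(x_0)|\le L',\ |u(x)-u(y)|\le L'|x-y|^{\theta/2}\text{ for all }x,y\in\Omega\big\},$$
which is compact by the Arzel\`a--Ascoli theorem. Since $L'n^{-\theta/2}\le\delta$ for large $n$, the lemma follows.
\end{proof}

\end{document}
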